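\documentclass[letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The height of random Tamari intervals and Schnyder trees,\\ and a Painlev\'e III transcendent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit law of the maximal height of a uniform random Tamari interval of size $n$. On the scale $n^{3/4}$ it is given by a Painlev\'e~III transcendent, and its first two moments have closed forms. The same law, divided by three, describes the height of the trees of the minimal Schnyder wood of a random triangulation.

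We also show that the height of the Brownian growth-fragmentation tree, the universal limit attached to positive catalytic equations, is distributed as a multiple of the area of a Brownian excursion divided by an independent Gamma variable. Finally, we prove the Gaussian law predicted by Chapuy for the fluctuations between the two paths of an interval.

The method is to read the height-truncated catalytic equation as an inverse scattering problem.
\end{abstract}

\section{Introduction and main results}

We write Dyck paths as words in the steps $\mathsf U$ and $\mathsf D$, and the size of a path is its number of up steps. Suppose that a step $\mathsf D$ is followed by a Dyck factor $e$ which returns to its initial level only at its end. Replacing $\mathsf De$ by $e\mathsf D$ produces a higher path, and these moves generate the \emph{Tamari order}. A \emph{Tamari interval} is a pair $(P,Q)$ with $P\le Q$ in this order. Chapoton~\cite{Chapoton} counted the set $\mathcal I_n$ of intervals of size $n$:
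\begin{equation}\label{eq:count}
|\mathcal I_n|=\frac{2}{n(n+1)}\binom{4n+1}{n-1}\sim \frac89\sqrt{\frac{2}{3\pi}}\;\rho^{-n}n^{-5/2},\qquad \rho=\frac{27}{256}.
\end{equation}
Bernardi and Bonichon~\cite{BB} gave a bijection between $\mathcal I_n$ and rooted plane triangulations with $n$ internal vertices. Under it, $P$ becomes the contour of one of the three trees of the minimal Schnyder wood.

For a single random Dyck path, the height has been understood since de Bruijn, Knuth and Rice~\cite{BKR}. Its mean is asymptotic to $\sqrt{\pi n}$, and its limit law is a theta function, shared by all simple families of trees~\cite{FO}. The probabilistic study of intervals is much more recent. Chapuy~\cite{Chapuy} proved that the height of a \emph{uniformly chosen point} of $Q$, divided by $n^{3/4}$, tends to an explicit variable $Z$, and that $Z/3$ plays the same role for $P$. Contat and Curien~\cite{CC} then proved that the decomposition trees of positive catalytic equations, started from a large label, have a universal limit. This limit is the Brownian growth-fragmentation tree of Bertoin, Curien and Riera~\cite{BCR}.

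The counterpart of the theta law in this universality class has, to our knowledge, not been found. The maximum of a path does not reduce to a linear equation, as the height of a marked point does. We compute it here, and the answer is a Painlev\'e transcendent. Chapuy suggested in~\cite{Chapuy} that an integrable structure might lie behind Tamari intervals. This exhibits one, in the scaling limit.

\subsection{Main results}

Let $K_0$ be the modified Bessel function, and let $\varphi$ be the solution of the radial sinh-Gordon equation
\begin{equation}\label{eq:PIII}
\varphi''+\frac{\varphi'}{r}=8\sinh 2\varphi,\qquad \varphi(r)\sim\frac1\pi K_0(4r)\quad (r\to\infty).
\end{equation}
This is a form of the third Painlev\'e equation, and $\varphi$ belongs to the family studied by McCoy, Tracy and Wu~\cite{MTW}. Put
\begin{equation}\label{eq:G}
G(r)=4r\sinh^2\varphi-\frac r4\,\varphi'^2-\frac12\,\varphi'-2\,(1-e^{-\varphi}).
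\end{equation}
We will see that $G(r)=-2\frac{d}{dr}\log\det(I+L_r)$, where $L_r$ is the operator on $L^2(2,\infty)$ with kernel
\begin{equation}\label{eq:L}
L_r(k,k')=\frac{f_r(k)f_r(k')}{k+k'},\qquad f_r(k)=\frac{1}{\sqrt{2\pi}}\Big(\frac{k-2}{k+2}\Big)^{1/4}e^{-kr}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $(P_n,Q_n)$ be uniform in $\mathcal I_n$, let $H_n$ be the maximal height of $Q_n$, and let $\ell_n=(27n^3/2)^{1/4}$. Then $H_n/\ell_n$ converges in law, and with all moments, to a variable $\mathcal H$ characterized by
\begin{equation}\label{eq:main}
\frac{3}{2\sqrt\pi}\int_0^\infty \E\big[(u^{3/4}\mathcal H-r)_+\big]\,e^{-u}u^{-5/2}\,du=G(r),\qquad r>0 .
\end{equation}
Equivalently, for all real $s>2$,
\begin{equation}\label{eq:moments}
\E[\mathcal H^s]=\frac{2\sqrt\pi}{3}\,\frac{s(s-1)}{\Gamma(\frac{3s}4-\frac32)}\int_0^\infty r^{s-2}G(r)\,dr .
\end{equation}
Moreover $\P(H_n>yn^{3/4})\le Ce^{-cy^4}$ for all $n\geq1$ and $y\ge0$, with absolute constants $c,C>0$.
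\end{theorem}

The behaviour of $\varphi$ at the origin gives the first two moments.

\begin{corollary}\label{cor:mean}
We have $\E[\mathcal H]=\sqrt\pi/\Gamma(\frac14)$ and $\E[\mathcal H^2]=5\sqrt\pi/36$. Thus
\[
\E[H_n]\sim \frac{3^{3/4}\sqrt\pi}{2^{1/4}\,\Gamma(\frac14)}\,n^{3/4}\approx 0.937\,n^{3/4},
\qquad \E[H_n^2]\sim\frac5{12}\sqrt{\frac{3\pi}{2}}\;n^{3/2}.
\]
\end{corollary}

Comparing with~\cite{Chapuy}, the mean maximal height is asymptotically $\sqrt3$ times the mean height of a random point. For a single Dyck path this ratio is $2$.

To pass to the lower path, write $\tilde P(j)$ for the height at which the $j$-th up step of $P$ starts. Chapuy proved that $\tilde Q_n-3\tilde P_n$ has second moment $O(n)$ at a random index, and predicted a Gaussian limit law. We confirm this.

\begin{theorem}\label{thm:gauss}
Let $J$ be uniform on $\{1,\dots,n\}$. Then $(\tilde Q_n(J)-3\tilde P_n(J))/\sqrt n$ converges in law, and with all moments, to a standard Gaussian variable. Moreover $\max_j|\tilde Q_n(j)-3\tilde P_n(j)|$ is $O(\sqrt n\log n)$ in every $L^p$.
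\end{theorem}

\begin{corollary}\label{cor:schnyder}
The height of each tree of the minimal Schnyder wood of a uniform rooted plane triangulation with $n$ internal vertices, divided by $\ell_n$, converges in law and with all moments to $\mathcal H/3$.
\end{corollary}
\begin{proof}
By~\cite{BB} and the symmetry between the three colours, this height has the law of $\max P_n=1+\max_j\tilde P_n(j)$. Apply Theorems~\ref{thm:main} and~\ref{thm:gauss}.
\end{proof}

When the size is left free, the Painlev\'e function degenerates to an Airy function. A \emph{contact} of a path is a point at height $0$, and $c(P)$ denotes the number of contacts. Among the intervals with $c(P)=p$, choose one with probability proportional to $\rho^{\text{size}}$, and let $H^{(p)}$ be the maximal height of its upper path. Let $\mathcal A$ be the area under a normalized Brownian excursion, and let $\Gamma_2$ be an independent variable with density $ye^{-y}$ on $\mathbb R_+$.

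\begin{theorem}\label{thm:airy}
When $p\to\infty$ we have the convergence in law
\[
\frac{H^{(p)}}{p^{3/2}}\longrightarrow\frac{\sqrt2}{3}\cdot\frac{\mathcal A}{\Gamma_2}.
\]
\end{theorem}

This law is universal. Consider an equation $F=t\,\mathsf Q(y,F,\Delta F,\dots,\Delta^{(K)}F)$, where the $\Delta^{(i)}$ are divided differences at $y=0$ and $\mathsf Q$ is a polynomial with nonnegative coefficients. Suppose that it satisfies the standing assumptions of~\cite{CC} (non-linearity, connectivity and aperiodicity). The scaling limit theorem of~\cite{CC} concerns its critical Boltzmann tree with root label $m$. It states that this tree, with distances multiplied by $c_{\mathsf Q}m^{-3/2}$ for some $c_{\mathsf Q}>0$, converges in law to the Brownian growth-fragmentation tree $\mathcal T_{3/2}$. The convergence holds in particular for the rooted Gromov--Hausdorff topology.

\begin{corollary}\label{cor:universal}
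The height of $\mathcal T_{3/2}$ is distributed as a constant multiple of $\mathcal A/\Gamma_2$. Hence, for every equation as above, the height of the critical Boltzmann tree with root label $m$, divided by $m^{3/2}$, converges in law to a constant multiple of $\mathcal A/\Gamma_2$.
\end{corollary}

\subsection{From a catalytic equation to an inverse scattering problem}

Bounding the height turns the catalytic equation into a recursion. At each step, this recursion involves the unknown value of the series at $x=1$. In the scaling limit it becomes a Riccati equation, which is equivalent to
\[
\psi''(r)=\big(Y^3-3Y+2-g(r)\big)\,\psi(r).
\]
Here $r$ is the height and $Y$ is the catalytic variable. The potential $g$ is the limit of the unknown values at $x=1$, and it is what we want to compute.

The main observation is that an interval of small height has few contacts. Consequently $\psi'/\psi$ is asymptotically \emph{affine in $Y$} when $r\to0$, while the energy is a \emph{cubic} in $Y$. This determines the scattering data of $g$ explicitly. Marchenko's method~\cite{Marchenko} then recovers $g$ as a Fredholm determinant.

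\subsection{Comments, questions, and plan of the paper}

Apart from the enumerative input, the results that we quote are the small-$r$ asymptotics of $\varphi$ from~\cite{MTW} and the Laplace transform of $\mathcal A$. The theorem of~\cite{CC} is used for Corollary~\ref{cor:universal} only. The passage from the determinant to~\eqref{eq:PIII} follows ideas of~\cite{MTW,TW}, and we include the short computation. The same function $\varphi$ appears in the work of Cecotti and Vafa~\cite{CV} on the cubic superpotential.

We expect Theorem~\ref{thm:main} to hold for all the equations of Corollary~\ref{cor:universal}, conditioned on their size. We do not prove this. Proposition~\ref{prop:rigid}, which identifies the limit, does not refer to Tamari intervals, but its hypotheses would have to be checked in that generality. We also do not solve the \emph{discrete} recursion in closed form, as Bouttier, Di Francesco and Guitter~\cite{BDFG} did for distances in planar maps.

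Section~\ref{sec:discrete} contains the recursion and two estimates. In Section~\ref{sec:limit} we take its scaling limit and solve it. Section~\ref{sec:fixed} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:mean}. Theorem~\ref{thm:gauss} is proved in Section~\ref{sec:gauss}, and the last two statements in Section~\ref{sec:airy}. The letters $c,C$ denote positive constants which may change from line to line.

\section{Intervals of bounded height}\label{sec:discrete}

\subsection{The classical equation and its solution, after \cite{Chapoton,BMFPR}}

A nonempty interval can be written in a unique way as
\begin{equation}\label{eq:decomp}
P=\mathsf UP_1'\mathsf DP_1''P_2,\qquad Q=\mathsf UQ_1\mathsf DQ_2,
\end{equation}
where $P_1',P_1''$ are Dyck paths and $(P_1'P_1'',Q_1)$, $(P_2,Q_2)$ are arbitrary intervals. Let $F=F(t,x)$ count intervals with weight $t^{\text{size}}x^{c(P)}$, and let $\Delta A=(A(x)-A(1))/(x-1)$. The decomposition gives
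\begin{equation}\label{eq:F}
F=x+xt\,F\,\Delta F .
\end{equation}
Let $z=z(t)$ be the series defined by $t=z(1-z)^3$, so that $z(\rho)=\frac14$. We will use the notation
\[
v=1-1/x,\qquad w=tF(t,x),\qquad a=tF(t,1),\qquad b=t(x-1).
\]
Then~\eqref{eq:F} reads $w(v+a-w)=b$. It is known that $a=z(1-2z)$. Solving the quadratic equation, with $\bar w$ denoting its other root, we get
\begin{equation}\label{eq:w}
w=\frac{v+a+R}2,\qquad \bar w=\frac{v+a-R}2,\qquad w\bar w=b,\qquad R=(z-v)\sqrt{1-4z(1-z)x}.
\end{equation}
At the critical point $(t,x)=(\rho,\frac43)$ we have $v=\frac14$ and $w=\bar w=\omega$, where $\omega:=\frac3{16}$. Expanding the square root gives, for $p\ge1$,
\begin{equation}\label{eq:coef}
[x^p]\,w=\frac12\left|\binom{1/2}{p}\right|(1-z)\big(4z(1-z)\big)^p\,\frac{(1-4z)p+1+2z}{p+1}.
\end{equation}
In particular $\omega_p:=(\frac43)^p[x^p]w(\rho,x)\sim\frac{9}{32\sqrt\pi}p^{-5/2}$.

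\subsection{The truncated equation}

Let $w_h$ and $a_h$ be defined like $w$ and $a$, but counting only the intervals with $\max Q\le h$. Put
\[
d_h=w-w_h,\qquad e_h=a-a_h=\sum_n|\mathcal I_n|\,\P(H_n>h)\,t^{n+1}.
\]
These series have nonnegative coefficients, so they converge for $|t|\le\rho$, $|x|\le\frac43$. In~\eqref{eq:decomp} we have $\max Q=\max(1+\max Q_1,\max Q_2)$. Therefore
\begin{equation}\label{eq:wh}
w_0=tx,\qquad w_{h+1}\,(v+a_h-w_h)=b,
\end{equation}
and comparing with the equation for $w$,
\begin{equation}\label{eq:rec}
d_{h+1}=\frac{w\,w_{h+1}}{t}\,\Delta d_h=\frac{w\,(d_h-e_h)}{\bar w+d_h-e_h}.
\end{equation}

\subsection{Two estimates}

The last bound of the next lemma expresses that low intervals have few contacts.

\begin{lemma}\label{lem:crit}
At $(t,x)=(\rho,\frac43)$, for all $h\ge1$,
\[
d_h\le Ch^{-1},\qquad x\partial_xd_h\le Ch^{-1/3},\qquad (x\partial_x)^2w_h\le Ch^{1/3}.
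\]
\end{lemma}
\begin{proof}
At this point $w=\bar w=\omega$ and $0\le e_h\le d_h$. So~\eqref{eq:rec} gives $1/d_{h+1}\ge1/d_h+1/\omega$, whence the first bound.

Keep $t=\rho$ and let primes denote derivatives in $v$. It suffices to bound $d_h'$ and $w_h''$ at $v=\frac14$. Both $d_h$ and $w_h$ have nonnegative coefficients in $v$. Moreover $w_h$ is rational, hence smooth on $[0,\frac14]$. Since $R=(\frac14-v)^{3/2}(1-v)^{-1/2}$, we have $w'(\frac14)=\frac12$, and for $0<s\le\frac14$,
\[
d_h'(\tfrac14)\le d_h'(\tfrac14-s)+w'(\tfrac14)-w'(\tfrac14-s)\le \frac{d_h(\frac14)}{s}+C\sqrt s .
\]
The choice $s=\frac14h^{-2/3}$ gives the second bound.

Now write $W=w_{h+1}$ and differentiate $b/W=v+a_h-w_h$ twice. At $v=\frac14$ we have $b=\omega^2$, $b'=\omega$ and $b''=\frac12$, and we find
\[
W''=\frac{W^2}{\omega^2}\,w_h''+\frac{(W-\frac38W')^2}{2\omega^2W}.
\]
Here $\frac43\rho\le W\le\omega$, and $W-\frac38W'=\frac38d_{h+1}'-d_{h+1}=O((h+1)^{-1/3})$. Hence $w_{h+1}''\le w_h''+C(h+1)^{-2/3}$, and we sum over $h$.
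\end{proof}

For a fixed complex $t$ and a series $A=\sum A_px^p$, put $\|A\|=\sum|A_p|(\frac43)^p$.

\begin{lemma}\label{lem:complex}
For all complex $t$ with $|t|\le\rho$ and all $h\ge1$,
\[
\sum_{j\ge h}|e_j|\le\|d_h\|\le\frac Ch\exp\big(-ch\,|1-t/\rho|^{3/4}\big).
\]
\end{lemma}
\begin{proof}
The norm is submultiplicative, and $\|\Delta A\|\le3(\|A\|-|A(1)|)$. Also $\|w_{h+1}/t\|\le\omega/\rho=1/(3\omega)$. So~\eqref{eq:rec} gives
\[
\|d_{h+1}\|\le\gamma\,\big(\|d_h\|-|e_h|\big),\qquad\text{with }\gamma=\|w\|/\omega\le1 .
\]
The first inequality follows by telescoping. Iterating from time $\lfloor h/2\rfloor$ and using Lemma~\ref{lem:crit} gives $\|d_h\|\le C\gamma^{h/2}/h$. It remains to prove that $\gamma\le1-c|1-t/\rho|^{3/4}$.

By positivity, $(\frac43)^p|[x^p]w|\le\omega_p$ for all $p$. Since $[x^2]w=t^2+t^3+\cdots$, this inequality is strict for $p=2$ when $t\neq\rho$. By compactness we may therefore assume that $t$ is close to $\rho$.

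Let $\eta=1-4z$. Then $\eta\sim\sqrt{\frac32(1-t/\rho)}$, so $\Re\eta\ge|\eta|/2$. Also $\frac43\cdot4z(1-z)=1-\frac23\eta-\frac13\eta^2$. By~\eqref{eq:coef},
\[
(\tfrac43)^p|[x^p]w|\le C(1+p|\eta|)e^{-p|\eta|/4}\,\omega_p .
\]
This is at most $\omega_p/2$ for $p\ge C'/|\eta|$, with $C'$ large enough. The sum of $\omega_p$ over these $p$ is at least $c|\eta|^{3/2}$, which concludes.
\end{proof}

\section{The scaling limit: exact solution}\label{sec:limit}

\subsection{A Riccati equation}

For small $\eps>0$ we set
\[
z=\tfrac14(1-\eps^2),\qquad x=\tfrac43e^{-\eps^2Y/3},\qquad \kappa=\frac{2\eps^3}{3\sqrt3},\qquad k(Y)=(Y-1)\sqrt{Y+2},
\]
and we write $t_\eps$ for the corresponding value of $t$. Locally uniformly on $\Re Y>-2$,
\begin{equation}\label{eq:expand}
\begin{gathered}
t_\eps=\rho\big(1-\tfrac23\eps^4+O(\eps^6)\big),\qquad a=\tfrac18+O(\eps^4),\\
v=\tfrac14(1-\eps^2Y)+O(\eps^4),\qquad R=2\omega\kappa\,\big(k(Y)+O(\eps^2)\big).
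\end{gathered}
\end{equation}
With $h=\lfloor r/\kappa\rfloor$, define
\[
\delta_\eps(r,Y)=\frac{d_h}{\omega\kappa},\qquad g_\eps(r)=\frac{e_h}{\omega\kappa^2}.
\]

\begin{proposition}\label{prop:compact}
Every sequence $\eps\to0$ has a subsequence along which $\delta_\eps\to\delta$ locally uniformly on $\{r>0,\ \Re Y>0\}$, and $g_\eps\to g$ almost everywhere. The function $\delta$ is holomorphic in $Y$ and locally Lipschitz in $r$, and:
\begin{itemize}
\item[(a)] $|\delta|\le Cr^{-1}e^{-cr}$ and $0\le g\le Cr^{-2}e^{-cr}$; for real $Y$, $\delta$ is nonnegative and nonincreasing in $Y$;
\item[(b)] $\partial_r\delta=2k(Y)\,\delta-\delta^2-g$ for almost every $r$;
\item[(c)] $|\partial_Y\delta|\le Cr^{-1/3}$ and $|\partial_Y^2(k(Y)-\delta)|\le Cr^{1/3}$.
\end{itemize}
\end{proposition}
\begin{proof}
The sequence $e_h$ is nonincreasing. Hence Lemma~\ref{lem:complex} gives (a) for $\delta_\eps$ and $g_\eps$, uniformly in $\eps$, for $r\ge2\kappa$. Next we rewrite~\eqref{eq:rec} as
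\[
d_{h+1}-d_h=-e_h+\frac{(R-d_h+e_h)(d_h-e_h)}{\bar w+d_h-e_h}.
\]
By~\eqref{eq:expand} this says that, locally uniformly,
\[
\kappa^{-1}\big(\delta_\eps(r+\kappa,Y)-\delta_\eps(r,Y)\big)=2k(Y)\delta_\eps-\delta_\eps^2-g_\eps+O(\eps^2).
\]
The theorems of Montel, Arzel\`a--Ascoli and Helly provide the subsequence, and (b) holds in integrated form in the limit.

For (c), note that $\partial_Y=-\frac13\eps^2x\partial_x$ and that $\eps^2$ is a constant times $\kappa^{2/3}$. By positivity, Lemma~\ref{lem:crit} gives
\[
|\partial_Y\delta_\eps|\le Cr^{-1/3},\qquad |\partial_Y^2w_h|/(\omega\kappa)\le Cr^{1/3}.
\]
Finally $w_h=w-d_h$, and $\partial_Y^2w/(\omega\kappa)\to k''(Y)$ by~\eqref{eq:w} and~\eqref{eq:expand}.
\end{proof}

\subsection{Solving the equation}

\begin{proposition}\label{prop:rigid}
If $(\delta,g)$ has the properties listed in Proposition~\ref{prop:compact}, then for all $r>0$
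\[
\int_r^\infty g=-2\frac{d}{dr}\log\det(I+L_r).
\]
\end{proposition}

We now take $k$ as the variable. For $k\in\mathbb C\setminus(-\infty,-2]$, write $k=2\cosh\theta$ with $|\Im\theta|<\pi$, and put
\[
\zeta(k)=2\cosh(\theta/3),\qquad Y(k)=\zeta^2-2=2\cosh(2\theta/3).
\]
These functions are holomorphic, with $\zeta^3-3\zeta=k$ and $\Re\zeta>1$. If $\Re k\ge0$, then $\Re Y(k)\ge1$ and $k(Y(k))=k$. Also $Y(0)=1$. For $\Re k\ge0$ define
\[
m(r,k)=\exp\Big(-\int_r^\infty\delta(r',Y(k))\,dr'\Big),\qquad \psi(r,k)=e^{-kr}m(r,k).
\]
For fixed $r>0$, both $m$ and $1/m$ are bounded and holomorphic on the closed half-plane. Primes on $\psi$ and $m$ denote derivatives in $r$. By (b),
\begin{equation}\label{eq:schr}
\psi''=(k^2-g)\,\psi,\qquad -\psi'/\psi=u(r,Y(k)),\quad\text{where }u(r,Y):=k(Y)-\delta(r,Y).
\end{equation}
Equivalently $m''-2km'=-gm$. For real $k>0$ we have $0<m\le1$, and integrating twice from infinity gives
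\[
1-m(r,k)=\int_r^\infty\frac{1-e^{-2k(r'-r)}}{2k}\,g(r')m(r',k)\,dr'.
\]
By dominated convergence,
\begin{equation}\label{eq:largek}
\lim_{k\to+\infty}k\,(1-m(r,k))=\frac12\int_r^\infty g .
\end{equation}

\subsubsection*{First step: the scattering data}

By (a) and (c) we have $|\delta(r,1)-\delta(r,Y(k))|\le C\min(|Y(k)|r^{-1/3},r^{-1}e^{-cr})$. Hence the limit
\[
j(k)=\lim_{r\to0}\frac{m(r,k)}{m(r,0)}=\exp\int_0^\infty\big(\delta(r,1)-\delta(r,Y(k))\big)\,dr
\]
exists. It is holomorphic on $\Re k\ge0$, and $|\log j(k)|\le C\log(2+|k|)$.

\begin{lemma}\label{lem:jost}
The function $j$ is a constant multiple of
\[
j_0(k)=\frac{\zeta\sqrt{\zeta+2}}{\zeta+1}=\frac{\zeta\sqrt{k+2}}{\zeta^2-1}.
\]
\end{lemma}
\begin{proof}
The two expressions agree because $k+2=(\zeta-1)^2(\zeta+2)$.

Let $k\neq0$ be purely imaginary. Then $\psi(\cdot,k)$ and $\psi(\cdot,-k)$ are complex conjugate solutions of the same equation. Their Wronskian is constant, and equals $2k$ at infinity. Thus
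\begin{equation}\label{eq:wronskian}
|m(r,k)|^2\,\big(u(r,Y(k))-u(r,Y(-k))\big)=2k .
\end{equation}
Let $\beta(r)=\partial_Yu(r,1)$. By (a), $\beta(r)\ge k'(1)=\sqrt3$. By (c), when $r\to0$,
\[
u(r,Y(k))-u(r,Y(-k))=\big(Y(k)-Y(-k)\big)\big(\beta(r)+O(r^{1/3})\big).
\]
Letting $k\to0$ in~\eqref{eq:wronskian} gives $m(r,0)^2\beta(r)Y'(0)=1$. Dividing~\eqref{eq:wronskian} by this identity and letting $r\to0$, we obtain
\[
|j(k)|^2=\frac{2k\,Y'(0)}{Y(k)-Y(-k)}\qquad(k\in i\mathbb R).
\]

Now put $\zeta_\pm=\zeta(\pm k)$ and $\Sigma=\zeta_++\zeta_-$. Adding the two cubic equations gives $3\zeta_+\zeta_-=\Sigma^2-3$. It follows that
\[
k=\zeta_+\zeta_-(\zeta_+-\zeta_-),\qquad (\zeta_++2)(\zeta_-+2)=\tfrac13(\Sigma+3)^2,\qquad(\zeta_++1)(\zeta_-+1)=\tfrac13\Sigma(\Sigma+3).
\]
Therefore $|j_0(k)|^2=\sqrt3\,\zeta_+\zeta_-/\Sigma=\sqrt3\,k/(Y(k)-Y(-k))$ on $i\mathbb R$.

The harmonic function $\log|j/j_0|$ is thus constant on the boundary of the half-plane, and it has at most logarithmic growth. By Schwarz reflection and Liouville's theorem, it is constant.
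\end{proof}

Put $S(k)=j_0(-k)/j_0(k)$. This function is holomorphic on $\{\Re k\ge0\}\setminus[2,\infty)$. It is bounded there, since $|j_0(k)|$ is comparable to $(1+|k|)^{1/6}$.

We compute its jump at a point $k>2$. The three roots of $\zeta^3-3\zeta=-k$ are $\zeta(-k+i0)$, $\zeta(-k-i0)$ and $-\zeta(k)$. The sum of $\zeta/(\zeta^2-1)$ over these roots is zero. Using the second expression of $j_0$, we get
\begin{equation}\label{eq:jump}
S(k+i0)-S(k-i0)=-i\sqrt{\frac{k-2}{k+2}} .
\end{equation}

\subsubsection*{Second step: a linear integral equation}

Fix $0<r_0<r$. Let $\sigma(\cdot,k)$ solve the linear equation in~\eqref{eq:schr} with $\sigma=0$ and $\sigma'=1$ at $r_0$. It is entire in $k$. By Gronwall's lemma, $k\,\sigma(r,k)e^{-k(r-r_0)}$ is bounded on $\Re k\ge0$.

For $k\in i\mathbb R$, the value of the Wronskian shows that
\[
2k\,\sigma(r,k)=\psi(r_0,k)\psi(r,-k)-\psi(r_0,-k)\psi(r,k).
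\]
We rewrite this as
\[
m(r,-k)=\frac{\psi(r_0,-k)}{\psi(r_0,k)}\,e^{-2kr}m(r,k)+\frac{2k\,\sigma(r,k)e^{-k(r-r_0)}}{m(r_0,k)}.
\]
Take distinct $k_1,k_2>0$, and integrate upwards along $i\mathbb R$ against $\frac{dk}{2\pi i\,(k+k_1)(k+k_2)}$. The last term is bounded and holomorphic in the right half-plane, so it contributes zero. The left-hand side is computed by residues in the left half-plane.

The ratio $\psi(r_0,-k)/\psi(r_0,k)$ has modulus one, and it tends to $S(k)$ as $r_0\to0$ by Lemma~\ref{lem:jost}. By dominated convergence,
\[
\frac{m(r,k_1)-m(r,k_2)}{k_2-k_1}=\frac1{2\pi i}\int_{i\mathbb R}\frac{S(k)e^{-2kr}m(r,k)}{(k+k_1)(k+k_2)}\,dk=-\int_2^\infty\frac{f_r(k)^2\,m(r,k)}{(k+k_1)(k+k_2)}\,dk .
\]
For the second equality we folded the contour onto the cut and used~\eqref{eq:jump}. Multiplying by $k_2$ and letting $k_2\to\infty$, we obtain
\begin{equation}\label{eq:marchenko}
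m(r,k_1)+\int_2^\infty\frac{f_r(k)^2\,m(r,k)}{k+k_1}\,dk=1 .
\end{equation}
In other words $(I+L_r)(f_rm)=f_r$. Since $\partial_rL_r=-f_r\otimes f_r$, the operator $L_r=\int_r^\infty f_{r'}\otimes f_{r'}\,dr'$ is positive and of trace class. Letting $k_1\to\infty$ in~\eqref{eq:marchenko} and using~\eqref{eq:largek}, we conclude that
\[
\frac12\int_r^\infty g=\langle f_r,(I+L_r)^{-1}f_r\rangle=-\frac d{dr}\log\det(I+L_r).
\]
This proves Proposition~\ref{prop:rigid}. \qed

\subsection{The Painlev\'e equation}

\begin{proposition}\label{prop:painleve}
We have $-2\frac{d}{dr}\log\det(I+L_r)=G(r)$. Moreover, when $r\to0$,
\begin{equation}\label{eq:smallr}
G(r)=\frac5{36r}-2+O(r^{1/3}).
\end{equation}
\end{proposition}
\begin{proof}
For $r_+,r_->0$ let $E(\theta)=(2\pi)^{-1/2}\exp(-r_+e^\theta-r_-e^{-\theta})$ and $f_\pm=e^{\pm\theta/2}E$. Consider on $L^2(\mathbb R)$ the operator with kernel
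\[
\mathcal L(\theta,\theta')=\frac{E(\theta)E(\theta')}{2\cosh\frac{\theta-\theta'}2}.
\]
It is positive and of trace class, with norm at most $\frac12$. Writing $\partial_\pm=\partial/\partial r_\pm$, we have $\partial_\pm\mathcal L=-f_\pm\otimes f_\pm$ and $\partial_-f_+=-f_-$. Put
\[
T=\log\det(I+\mathcal L),\qquad\phi=T-\log\det(I-\mathcal L),\qquad\mathcal R=(I+\mathcal L)^{-1}.
\]
By translation of $\theta$, the functions $T$ and $\phi$ depend only on $r=\sqrt{r_+r_-}$.

The kernel of $\mathcal L-f_+\otimes f_-$ is $-e^{\theta-\theta'}\mathcal L(\theta,\theta')$, so this operator has the same Fredholm determinant as $-\mathcal L$. Hence $1-\langle f_-,\mathcal Rf_+\rangle=e^{-\phi}$. Differentiating $\partial_+T=-\langle f_+,\mathcal Rf_+\rangle$ then gives
\[
\partial_-\partial_+T=2\langle f_-,\mathcal Rf_+\rangle-\langle f_-,\mathcal Rf_+\rangle^2=1-e^{-2\phi}.
\]
The same computation for $-\mathcal L$ gives $\partial_-\partial_+(T-\phi)=1-e^{2\phi}$. In the variable $r$, these two equations become
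\[
(rT')'=4r(1-e^{-2\phi}),\qquad(r\phi')'=8r\sinh2\phi .
\]
At infinity $\phi\sim2\operatorname{tr}\mathcal L=\frac1\pi K_0(4r)$, so $\phi=\varphi$. Moreover
\[
T'=\tfrac12\varphi'+\tfrac r4\varphi'^2-4r\sinh^2\varphi .
\]
Indeed, after multiplication by $r$ both sides have the same derivative and vanish at infinity.

Now take $r_+=r_-=r$. Then $\mathcal L$ preserves odd functions, on which it has the kernel
\[
\mathcal L(\theta,\theta')-\mathcal L(\theta,-\theta')=E(\theta)E(\theta')\,\frac{2\sinh\frac\theta2\sinh\frac{\theta'}2}{\cosh\theta+\cosh\theta'}\qquad(\theta,\theta'>0).
\]
The change of variables $k=2\cosh\theta$ identifies this restriction with $L_r$. The odd part of $\partial_r\mathcal L$ is $-\frac12(f_+-f_-)^{\otimes2}$. Therefore
\[
\frac d{dr}\log\det(I+L_r)=-\tfrac12\langle f_+-f_-,\mathcal R(f_+-f_-)\rangle=\tfrac12T'+1-e^{-\varphi}=-\tfrac12G(r).
\]

By~\cite{MTW}, for $0<\lambda<1/\pi$ the solution of our equation which behaves as $2\lambda K_0(4r)$ at infinity equals $-\frac2\pi\arcsin(\pi\lambda)\log r+O(1)$ at the origin. Here $\lambda=\frac1{2\pi}$, so $\varphi=-\frac13\log r+O(1)$. The equation then gives $(r\varphi')'=O(r^{1/3})$, hence $r\varphi'=-\frac13+O(r^{4/3})$. Substituting in~\eqref{eq:G} yields~\eqref{eq:smallr}.
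\end{proof}

The three propositions of this section, together with the uniform bound on $g_\eps$, show that
\begin{equation}\label{eq:conv}
\frac1{\omega\kappa}\sum_{j\ge h}e_j(t_\eps)\longrightarrow G(r)\qquad\text{when }\eps\to0\text{ and }\kappa h\to r>0 .
\end{equation}

\section{Asymptotics at fixed size}\label{sec:fixed}

We extract coefficients with the following elementary local limit lemma.

\begin{lemma}\label{lem:local}
Let $(b_N(n))_{n\ge0}$ be summable sequences, and put $B_N(\lambda)=\frac1N\sum_nb_N(n)e^{-\lambda n/N}$. Assume that $B_N(\lambda)\to B(\lambda)$ for every real $\lambda>0$, and that $|B_N(i\theta)|\le C(1+|\theta|)^{-3/2}$ for $|\theta|\le\pi N$. Then $B$ is the Laplace transform of a bounded continuous function $b_\infty$, and $b_N(n)\to b_\infty(u)$ whenever $n/N\to u$.
\end{lemma}
\begin{proof}
The functions $u\mapsto\frac1{2\pi}\int_{-\pi N}^{\pi N}B_N(i\theta)e^{i\theta u}d\theta$ take the value $b_N(n)$ at $u=n/N$. They are uniformly bounded and equicontinuous. Any locally uniform limit on $[0,\infty)$ has Laplace transform $B$, so there is only one.
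\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We start from the identity
\[
\sum_{j\ge h}e_j=\sum_n|\mathcal I_n|\,\E(H_n-h)_+\,t^{n+1}.
\]
Apply Cauchy's formula on the circle $t=\rho e^{-\lambda/n+i\theta}$, with $0\le\lambda\le n$. On this circle $|1-t/\rho|\ge c(\lambda/n+|\theta|)$. So Lemma~\ref{lem:complex} and~\eqref{eq:count} give
\[
\E(H_n-h)_+\le Cn^{5/2}h^{-7/3}\exp\big(\lambda-ch(\lambda/n)^{3/4}\big).
\]
For $h=yn^{3/4}\le n$ with $y\ge1$, choose $\lambda=(cy/2)^4$, where we may assume $c\le2$. We get $\E(H_n-h)_+\le Cn^{3/4}e^{-(cy/2)^4}$. The tail bound follows by Markov's inequality.

Now fix $r>0$, let $h=\lfloor r\ell_N\rfloor$, and put
\[
b_N(n)=N\ell_N\,|\mathcal I_n|\,\rho^n\,\E(H_n-h)_+ .
\]
For real $\lambda>0$, define $\eps$ by $t_\eps=\rho e^{-\lambda/N}$. Then $\kappa\sim\lambda^{3/4}/\ell_N$, and~\eqref{eq:conv} gives
\[
B_N(\lambda)\longrightarrow\tfrac{16}9\,\lambda^{3/4}\,G(\lambda^{3/4}r).
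\]
The bound on $B_N(i\theta)$ required by Lemma~\ref{lem:local} follows from Lemma~\ref{lem:complex}. Moreover, by~\eqref{eq:count}, when $n/N\to u>0$,
\[
b_N(n)=\frac8{3\sqrt\pi}\,u^{-5/2}\,\E\big(u^{3/4}H_n/\ell_n-r\big)_++o(1).
\]
Taking $n=N$, we see that $\E(H_n/\ell_n-r)_+$ converges for every $r>0$. Given the tail bound, this implies that $H_n/\ell_n$ converges in law, and with all moments, to some variable $\mathcal H$. Consequently
\[
b_\infty(u)=\frac8{3\sqrt\pi}\,u^{-5/2}\,\E(u^{3/4}\mathcal H-r)_+ ,
\]
and its Laplace transform at $\lambda=1$ gives~\eqref{eq:main}. Multiplying~\eqref{eq:main} by $r^{s-2}$ and integrating gives~\eqref{eq:moments}, which determines the law of $\mathcal H$. \qed

\subsection{Proof of Corollary~\ref{cor:mean}}

In~\eqref{eq:main}, write $e^{-u}=1+(e^{-u}-1)$. For $X\ge0$ we have $\int_0^\infty(u^{3/4}X-r)_+u^{-5/2}du=2X^2/(3r)$. The other part has a limit when $r\to0$, by monotone convergence. Thus
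\[
G(r)=\frac{\E[\mathcal H^2]}{\sqrt\pi\,r}+\frac3{2\sqrt\pi}\,\Gamma(-\tfrac34)\,\E[\mathcal H]+o(1).
\]
Compare with~\eqref{eq:smallr}, using $\Gamma(-\frac34)=-\frac43\Gamma(\frac14)$. \qed

\section{Comparing the two paths}\label{sec:gauss}

\subsection{The enriched equation and its solution}

Let $M(x,y)$ count intervals with a marked index $j$, with weight $t^{\text{size}}s_1^{\tilde P(j)}s_2^{\tilde Q(j)}$. The variables $x$ and $y$ mark the contacts of $P$ before and after its $j$-th up step. Chapuy~\cite[Proposition 4.1]{Chapuy} derived an equation for this series from~\eqref{eq:decomp}. Since $1-xt\Delta F=x/F(x)$, his equation can be written
\begin{equation}\label{eq:M}
\frac{M(x,y)}{F(x)}=\frac{F(y)}y-1+\frac{s_2tF(y)}{y}\left(s_1\frac{M(1,y)-M(1,1)}{1-1/y}+\frac{M(x,y)-M(1,y)}{1-1/x}\right).
\end{equation}
It can be solved for all $s_1,s_2$, a question left open in~\cite{Chapuy}, by cancelling both kernels at once. Put
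\[
\Phi(v)=s_2t\,(1-s_1v)\,F\Big(\frac1{1-v}\Big)F\Big(\frac1{1-s_1v}\Big).
\]
This series has nonnegative coefficients, because $F(y)$ is divisible by $y$.

\begin{lemma}\label{lem:M}
Let $V$ be the power series in $t$ such that $V=\Phi(V)$. Then
\[
M(1,1)=\frac V{s_2t}-F\Big(\frac1{1-V}\Big).
\]
In particular $M(1,1)$ is algebraic.
\end{lemma}
\begin{proof}
Substitute $x=1/(1-V)$ and $y=1/(1-s_1V)$ in~\eqref{eq:M}. Then $s_2tF(y)/y=V/F(x)$, so the last term equals $(M(x,y)-M(1,1))/F(x)$. What remains is $M(1,1)=F(x)F(y)/y-F(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}

Let $D_n=\tilde Q_n(J)-3\tilde P_n(J)$, and take $s_1=e^{-3\vartheta}$, $s_2=e^\vartheta$. Then
\[
M:=M(1,1)=\sum_nn\,|\mathcal I_n|\,\E[e^{\vartheta D_n}]\,t^n .
\]
View $w$ and $\bar w$ as functions of $v$. From $w\bar w=tv/(1-v)$ we get
\begin{equation}\label{eq:Phi}
\Big(\frac{\Phi(v)}v\Big)^2=s_1s_2^2\,\frac{1-s_1v}{1-v}\cdot\frac{w(v)}{\bar w(v)}\cdot\frac{w(s_1v)}{\bar w(s_1v)} .
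\end{equation}
Set $t=t_\eps$, $v=\frac14(1-\eps^2Y)$ and $\vartheta=\alpha\eps^2/3$. The logarithm of $s_1s_2^2\frac{1-s_1v}{1-v}$ is $-\vartheta+\frac{3\vartheta v}{1-v}+O(\vartheta^2)=O(\eps^4)$. By~\eqref{eq:expand}, locally uniformly for $\Re Y>-2$ and $\Re(Y+\alpha)>-2$,
\begin{equation}\label{eq:logPhi}
\log\frac{\Phi(v)}v=\kappa\,\big(k(Y)+k(Y+\alpha)+O(\eps)\big).
\end{equation}

\emph{The maximum.} For $Y=0$ and $\alpha\in[-1,1]$, the right-hand side of~\eqref{eq:logPhi} is negative when $\eps$ is small. So $\Phi(\frac14)<\frac14$. By positivity the series $V$ converges, with $V\le\frac14$, and therefore $M\le C$. Taking $\eps=n^{-1/4}$ and $\alpha=\pm1$, and keeping only the term in $t^n$, we get
\[
\E\Big[\sum_{j=1}^n\exp\Big(\frac{|\tilde Q_n(j)-3\tilde P_n(j)|}{3\sqrt n}\Big)\Big]\le Cn^{5/2}.
\]
This implies the second assertion of the theorem.

\emph{The moments.} At $\vartheta=0$ we have $V=z$, and~\eqref{eq:Phi} gives $\Phi'(z)=1-\sqrt{1-4z}/(1-z)$. At $v=z$ the quantity under the square root in~\eqref{eq:w} is $1-4z$. By the implicit function theorem, the algebraic functions $M_j(t)=\partial_\vartheta^jM|_{\vartheta=0}$ therefore have no singularity in $|t|\le\rho$ other than $\rho$.

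Now let $\alpha$ be complex and small. The function $k$ has a simple zero at $1$. By Rouch\'e's theorem and~\eqref{eq:logPhi}, we have $V=\frac14(1-\eps^2Y)$, where $Y$ is within $O(\eps)$ of the root near $1$ of $k(Y)+k(Y+\alpha)=0$. Since $k(Y)^2=Y^3-3Y+2$, this root is
\[
-\frac\alpha2+\sqrt{1-\frac{\alpha^2}{12}} .
\]
Lemma~\ref{lem:M} and~\eqref{eq:expand} then give, uniformly in $\alpha$,
\[
\rho M=\frac1{16}-\frac\vartheta{16}-\frac18\sqrt{\eps^4-\tfrac34\vartheta^2}+O(\eps^3).
\]
Put $\tau=1-t/\rho$, so that $\eps^4=\frac32\tau(1+O(\eps^2))$. By Cauchy's estimates in $\alpha$, when $\tau\to0^+$,
\[
M_j(t)=\text{const}-C_0\,\partial_\vartheta^j\sqrt{\tau-\vartheta^2/2}\,\Big|_{\vartheta=0}+O(\tau^{3/4-j/2}),
\]
where $C_0>0$ does not depend on $j$. As $M_j$ is algebraic, this gives the beginning of its Puiseux expansion. The transfer theorem~\cite{FS} yields
\[
\E[D_n^j]=\frac{[t^n]M_j}{[t^n]M_0}=\partial_\vartheta^j\,e^{n\vartheta^2/2}\Big|_{\vartheta=0}+o(n^{j/2}).
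\]
These are the Gaussian moments. \qed

\section{Intervals with many contacts}\label{sec:airy}

\subsection{Proof of Theorem~\ref{thm:airy}}

In this subsection $t=\rho$. We first estimate $e_h=\rho\sum_n|\mathcal I_n|\rho^n\P(H_n>h)$. By Theorem~\ref{thm:main} this is asymptotically a Riemann sum, and the tail bound provides the domination. With Corollary~\ref{cor:mean} we get
\[
e_h\sim\rho\cdot\frac8{3\sqrt\pi}\cdot\frac23\cdot\frac{\E[\mathcal H^2]}{h^2}=\frac{5\,\omega}{36\,h^2}.
\]

Define $x$, $\kappa$ and $\delta_\eps$ as in Section~\ref{sec:limit}, but with $t=\rho$ and $Y>0$ real. The expansion of $R$ in~\eqref{eq:expand} now holds with $k=Y^{3/2}$. As in Proposition~\ref{prop:compact}, any subsequential limit $\delta$ satisfies
\[
0\le\delta\le C/r,\qquad \partial_r\delta=2k\delta-\delta^2-\frac5{36r^2}.
\]
So $\psi=\exp(-kr+\int_1^r\delta)$ is a decaying solution of $\psi''=(k^2-\frac5{36r^2})\psi$. It is therefore proportional to $\sqrt rK_{1/3}(kr)$, that is, to $r^{1/6}\Ai(\Lambda Y)$ with $\Lambda=(3r/2)^{2/3}$. This determines $\delta$:
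\[
\delta(r,Y)=Y^{3/2}+\frac1{6r}+\Lambda^{-1/2}\,Y\,\frac{\Ai'(\Lambda Y)}{\Ai(\Lambda Y)} .
\]
Let $-\alpha_1,-\alpha_2,\dots$ be the zeros of $\Ai$. Hadamard's factorization gives $(\Ai'/\Ai)'(\xi)=-\sum_j(\xi+\alpha_j)^{-2}$. Hence
\begin{equation}\label{eq:laplace}
\partial_Y^2\delta=\int_0^\infty q^2e^{-qY}\Big(\frac3{4\sqrt\pi}\,q^{-5/2}-\Lambda^{-5/2}\sum_j\alpha_je^{-\alpha_jq/\Lambda}\Big)\,dq .
\end{equation}

To extract a coefficient, we bound $d_h$ on the circle $x=\frac43e^{i\theta}$, $|\theta|\le\pi$. By~\eqref{eq:w},
\[
w=\omega+\tfrac38i\theta+c(-i\theta)^{3/2}+O(\theta^2).
\]
Also $|w|<\omega$ for $\theta\ne0$, by aperiodicity. So $|w|\le\omega e^{-c|\theta|^{3/2}}$. Since $|w_{h+1}|\le\omega$ and $|b|\ge\omega^2$, the recursion $d_{h+1}=ww_{h+1}(d_h-e_h)/b$ gives
\[
|d_{h+1}|\le e^{-c|\theta|^{3/2}}\,(|d_h|+e_h).
\]
Iterating from time $\lfloor h/2\rfloor$, we get $|d_h|\le C\min(h^{-1},h^{-2}|\theta|^{-3/2})$.

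Now take $\eps^2=3/N$, so that $\kappa=2N^{-3/2}$, and take $h=\lfloor yN^{3/2}\rfloor$, so that $r=2y$. The bound just proved allows us to apply Lemma~\ref{lem:local} to
\[
b_N(p)=\frac{N}{\omega\kappa}\,\Big(\frac43\Big)^p[x^p]d_h=\frac{N\omega_p}{\omega\kappa}\;\P(H^{(p)}>h).
\]
The limit $b_\infty(q)$ is the bracket in~\eqref{eq:laplace}. For $p=N$, the factor $N\omega_p/(\omega\kappa)$ tends to $\frac3{4\sqrt\pi}$. Therefore
\[
\P\big(H^{(p)}\le yp^{3/2}\big)\longrightarrow\frac{4\sqrt\pi}3\,s^{5/2}\sum_j\alpha_je^{-\alpha_js},\qquad s=(3y)^{-2/3}.
\]
The formula of Darling and Louchard (see~\cite{Janson}) states that
\[
\sum_je^{-\alpha_js}=\frac{\E[e^{-\mu\mathcal A}]}{2\sqrt\pi\,s^{3/2}},\qquad\mu=\sqrt2\,s^{3/2}.
\]
Differentiating it in $s$, we see that our limit equals $\E[(1+\mu\mathcal A)e^{-\mu\mathcal A}]=\P(\Gamma_2\ge\mu\mathcal A)$. Since $\mu=\sqrt2/(3y)$, the theorem follows. \qed

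\subsection{Proof of Corollary~\ref{cor:universal}}

The tree $\mathcal T_{3/2}$ does not depend on the equation, so it is enough to treat one example. Applying~\eqref{eq:decomp} recursively associates a binary tree to each nonempty interval. Its nodes, in prefix order, correspond to the up steps. The path from the root to the $j$-th node makes $\tilde Q(j)$ left turns, and we call $\tilde R(j)$ its number of right turns.

We first compare $\tilde R$ with $\tilde Q$. Let $A(x)$ count intervals with a marked node $j$, with weight $t^{\text{size}}x^{c(P)}e^{\vartheta(\tilde Q(j)-3\tilde R(j))}$. Then
\[
A=(F-x)+e^\vartheta xt\,F\,\Delta A+e^{-3\vartheta}xt\,A\,\Delta F .
\]
Evaluate at $x=\frac43$, $t=t_\eps$ and $\vartheta=\pm\eps^2$. We get $A\le F+4\big(e^\vartheta w+e^{-3\vartheta}(w-a)\big)A$, and the same inequality holds for every truncation of $A$ in $t$. By~\eqref{eq:expand} at $Y=0$, the factor in front of $A$ is
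\[
\tfrac34e^\vartheta+\tfrac14e^{-3\vartheta}+4R+O(\eps^4)\le1-c\,\eps^3 .
\]
Hence $A\le C\eps^{-3}$. Take $\eps^2=1/p$, and let $n$ be the size of the random interval of Theorem~\ref{thm:airy}. Keeping only the term in $x^p$, we obtain
\[
\E\Big[(t_\eps/\rho)^n\max_je^{|\tilde Q(j)-3\tilde R(j)|/p}\Big]\le Cp^4 .
\]
Moreover $n/p^2$ is tight. Indeed, by~\eqref{eq:coef} with $1-4z=\lambda/p$, the expectation $\E[(t/\rho)^n]$ tends to $(1+\frac23\lambda)e^{-2\lambda/3}$, which tends to $1$ when $\lambda\to0$. It follows that $\max_j|\tilde Q(j)-3\tilde R(j)|=O(p\log p)$ in probability. The binary tree thus has height $\frac43H^{(p)}+o(p^{3/2})$ in probability.

Finally, put $\hat F(t,y)=F(t,1+y)-1-y$. By~\eqref{eq:F},
\[
\hat F=t\,(1+y)(1+y+\hat F)(1+\Delta\hat F).
\]
This equation satisfies the assumptions of~\cite{CC}. It is non-linear, and each coefficient $[y^m]\hat F$ is nonzero and depends on its neighbours. Also, $\rho$ is the only dominant singularity of $\hat F(t,0)$.

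Bounding the height of the trees of~\cite{CC} or of our binary trees leads to the same recursion for generating functions. So the height of the Boltzmann tree with root label $m$ is distributed as the height of the binary tree of an interval chosen with weight $\rho^{\text{size}}\binom{c(P)}m$. Under this law $\P(c(P)=p)$ is proportional to $\omega_p(\frac34)^p\binom pm$, so $c(P)/m\to4$ in probability. Given $c(P)=p$, the interval is the one of Theorem~\ref{thm:airy}. The height divided by $m^{3/2}$ therefore converges in law to $\frac{32\sqrt2}{9}\,\mathcal A/\Gamma_2$. \qed

\end{document}
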